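\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FS}{\omega_{FS}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Nash type approximation theorem]{A Nash type approximation theorem for complex submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C40; Secondary 53C55, 32Q40, 32A25}

\keywords{Complex submanifolds, projectively induced metric, Bergman kernel, codimension, Ogiue's conjecture}

\begin{abstract}
We determine how well K\"ahler metrics can be approximated by complex submanifolds of $\C P^N$ for a given $N$. Tian's approximation theorem on an $n$-dimensional Hodge manifold uses about $k^n$ sections of the $k$-th power of the polarization. We prove that $O((\log k)^n)$ sections give the same error in any prescribed $C^r$ norm, and that this order is optimal on every manifold. Moreover, all Hodge manifolds of dimension $n$ embed holomorphically, with distortion at most $\eps$ up to scale, in a single projective space. We estimate its least dimension from both sides.
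\newline
We also find the order of the least codimension of a non-linear complex submanifold with pinched holomorphic curvature. In particular, positive sectional curvature occurs in codimension $O(n)$, which disproves a conjecture of Ogiue.
\end{abstract}

\maketitle

Nash's Embedding Theorem \cite{Na} says that every Riemannian metric is induced from a Euclidean space whose dimension depends only on that of the manifold. Complex submanifolds behave in the opposite way. By Calabi \cite{Ca}, the induced metric determines a complex submanifold of $\C P^N$ up to congruence, and not even an open piece of flat $\C^n$ is induced from any $\C P^N$.

\smallskip

Many classification results reflect this rigidity. Console, Di Scala and Olmos \cite{CDO} proved that a full complete complex submanifold with non-transitive normal holonomy is the complex orbit of the isotropy representation of an irreducible Hermitian symmetric space of rank at least three (see \cite{DV,CO} for local and hyperbolic versions). These orbits are Veronese, Segre and Pl\"ucker submanifolds and the complex Cayley plane. Compact K\"ahler--Einstein submanifolds have positive scalar curvature \cite{Hu} and are conjectured to be homogeneous; see \cite{LC} for surfaces.

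\smallskip

Ogiue \cite{Og} expected rigidity also from \emph{open} conditions. Let $\C P^N$ have holomorphic curvature $4$. He conjectured that a complete complex submanifold of dimension $n\geq 2$ is totally geodesic in each of the following cases: its holomorphic curvature satisfies $H>2$; its sectional curvature satisfies $K>1/2$; or $K>0$ and its codimension is less than $n(n+1)/2$, that of the Veronese submanifold. The first two statements were proved by Ros \cite{Ro} and by Ros and Verstraelen \cite{RV}. To our knowledge the third has remained open.

\medskip

Behind these problems lies a general question: \textit{up to a small error, which geometries do the complex submanifolds of a given $\C P^N$ have?}

Let $(M,\omega)$ be a \textit{Hodge manifold}, that is, a compact connected K\"ahler manifold such that $\omega$ is the curvature form of a Hermitian holomorphic line bundle $L$. If $N$ is not restricted, an answer is given by Tian's theorem \cite{Ti} (see also \cite{Bo,Ru}), in the form due to Catlin and Zelditch \cite{Cat,Ze}. An orthonormal basis of $H^0(M,L^k)$ embeds $M$, and the induced metric divided by $k$ is $\omega+O(k^{-2})$ in every $C^r$ norm. Here $N$ grows like $k^n$. Our first result replaces $k$ by $\log k$.

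Throughout, $C$ and $c$ denote positive \emph{absolute} constants, which may change from line to line.

\begin{theorem}\label{tian}
Let $(M,\omega)$ be a Hodge manifold of dimension $n$ and let $r\geq0$ be an integer.
\begin{enumerate}
\item For every large $k$ there is an embedding $f_k:M\to\C P^{N_k}$ by holomorphic sections of $L^k$ such that
$$N_k\leq\Big(\frac{C(r+1)\log k}{n}\Big)^n,\qquad \big\|\tfrac1k f_k^*\FS-\omega\big\|_{C^r}=O(k^{-2}).$$
\item If holomorphic maps $f_k:M\to\C P^{N_k}$ satisfy $\|\frac1k f_k^*\FS-\omega\|_{C^0}=O(k^{-\gamma})$ for some $\gamma>0$, then $\liminf N_k/(\log k)^n>0$.
\end{enumerate}
\end{theorem}

In terms of $N$, the error drops from $O(N^{-2/n})$ to $\exp(-c\,nN^{1/n}/(r+1))$; see Corollary~\ref{rate}. This holds for every smooth Hodge metric, real analytic or not.

\smallskip

For a fixed error, the ambient dimension need not depend on the manifold at all. Call a holomorphic embedding $f:M\to\C P^N$ an \textit{$\eps$-homothety} if, for some $t>0$,
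$$(1-\eps)\,t\omega\leq f^*\FS\leq(1+\eps)\,t\omega .$$
Let $N(n,\eps)$ be the least $N$ such that every $n$-dimensional Hodge manifold admits an $\eps$-homothety into $\C P^N$.

\begin{theorem}\label{nash}
Let $0<\eps\leq1/2$ and $\ell=\log(1/\eps)$. Then $N(n,\eps)$ is finite, and
$$c\,n\Big(1+\frac{c\,\ell}{n}\Big)^n\ \leq\ N(n,\eps)\ \leq\ C\,n\log(2n)\Big(1+\frac{C\ell}{n}\Big)^n .$$
Moreover, $N(n,\eps)\leq C\eps^{-2}n\log(2n+\ell)$. In the dimension given by either upper bound, the embedding can be chosen so that all sectional curvatures of $f^*\FS$ lie in $[-\eps,\eps]$.
\end{theorem}

The last result answers Ogiue's third question. Say that the holomorphic curvature is \textit{$(1-\eps)$-pinched} if $(1-\eps)h\leq H\leq h$ for some constant $h>0$.

\begin{theorem}\label{ogiue}
Consider complex submanifolds of complex projective spaces which have dimension $n\geq2$ and are not totally geodesic.
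\begin{enumerate}
\item For $0<\eps\leq1/4$, the least codimension of a complete one with $(1-\eps)$-pinched holomorphic curvature lies between
$$c\min\{n^2,\,n/\eps^2\}\quad\text{and}\quad C\min\{n^2,\,n/\eps^2\}.$$
\item The least codimension of a compact one with $K>0$ lies between $n$ and $Cn$.
\end{enumerate}
In particular, Ogiue's third conjecture is false for all large $n$.
\end{theorem}

The lower bound in (2) is classical. Part (1) is a quantitative form of O'Neill's theorem \cite{ON} that constant holomorphic curvature requires codimension at least $n(n+1)/2$.

Theorems~\ref{tian} and \ref{nash} are proved in Section~\ref{S3}, and Theorem~\ref{ogiue} in Section~\ref{S4}.

\medskip

The closest earlier results that we know are the following. Mu\~noz, Presas and Sols \cite{MPS} used Donaldson's method \cite{Do} to construct asymptotically holomorphic embeddings in $\C P^{2n+1}$ whose distortion is bounded as $k\to\infty$, but is not close to $1$. For flat abelian varieties, theta functions give exponential convergence (cf.\ \cite{Ke}). Random projections in the manner of Johnson and Lindenstrauss \cite{JL} are known to be almost isometric on submanifolds \cite{BW}, and Gromov \cite{Gr} used Dvoretzky's theorem to construct real immersions of small curvature. For Tian's embeddings a random projection needs a dimension of order $\eps^{-2}n\log k$, which gives neither Theorem~\ref{tian} nor Theorem~\ref{nash}.

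\medskip

Our main tool (Theorem~\ref{tool}) is a linear projection of Tian's embedding which almost preserves the inner products of \emph{nearby} points. This is enough to control the metric and its derivatives. We cut $M$ into cells on which the Bergman kernel is almost a polynomial of low degree, and let distant cells share the same ambient coordinates. The sharing is arranged either by a colouring, a device borrowed from \cite{Do}, or by the Lov\'asz Local Lemma, which has a similar use for metric embeddings in \cite{NN}. The lower bounds come from estimating the rank of a Gram matrix by its first two moments.

\section{Preliminaries}\label{S1}

\subsection{Notation and basic facts}\label{notation}

We write $\omega=i\sum g_{a\bar b}\,dz^a\wedge d\bar z^b$ and $|v|^2=\sum g_{a\bar b}v^a\bar v^b$. The Euclidean metric $g_0$ of $\C^n$ has K\"ahler form $\omega_0=i\partial\bar\partial|z|^2$, and $\FS=i\partial\bar\partial\log|Z|^2$. If $\varphi$ is a local potential, the curvature tensor is
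\begin{equation}\label{curv}
R(u,\bar v,w,\bar x)=-\varphi_{u\bar vw\bar x}+\sum g^{a\bar b}\varphi_{uw\bar b}\,\varphi_{a\bar v\bar x},
\end{equation}
where subscripts denote derivatives. For unit vectors $u,v$ with $\operatorname{Re}\langle u,v\rangle=0$,
\begin{equation}\label{sect}
K(u,v)=R(u,\bar u,v,\bar v)-\operatorname{Re}R(u,\bar v,u,\bar v),\qquad H(u)=2R(u,\bar u,u,\bar u).
\end{equation}
Put $R^0(u,\bar v,w,\bar x)=\langle u,v\rangle\langle w,x\rangle+\langle u,x\rangle\langle w,v\rangle$. This is the curvature tensor of $\C P^N$, for which $H=4$ and $1\leq K\leq4$. A complex submanifold with second fundamental form $\alpha$ satisfies
$$R(u,\bar v,w,\bar x)=R^0(u,\bar v,w,\bar x)-\langle\alpha(u,w),\alpha(v,x)\rangle .\leqno{\textit{(Gauss)}}$$

The norm $\|S\|$ of a multilinear form is its maximum modulus on unit vectors.

If a line bundle on $M^n$ is very ample and $m\geq2n+2$, then a generic $m$-tuple of its sections defines an embedding. So an immersion given by $m$ sections can be turned into an embedding by a perturbation which is arbitrarily small in $C^\infty$. It will therefore be enough to construct immersions.

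\subsection{Inner products and curvature}

A nowhere vanishing holomorphic map $F$ into a Hilbert space defines a map into its projective space. We denote by $g_F$ the induced tensor, which has potential $\log|F|^2$, and by $R_F$ its curvature. It is important that the constants in the next lemma do not depend on any dimension.

\begin{lemma}\label{cauchy}
Let $F$ and $G$ be holomorphic maps from the unit ball of $\C^n$ into Hilbert spaces, with $|F|\leq2$, $|F(0)|\geq\frac12$ and $g_F(0)\geq\frac12g_0$. Suppose that $\delta\leq c$ and that
$$|\langle G(z),G(w)\rangle-\langle F(z),F(w)\rangle|\leq\delta\quad\text{for all }z,w.$$
Then $G(0)\neq0$, the form $g_G(0)$ is positive definite, and at the origin
$$\|g_G-g_F\|+\|R_G-R_F\|\leq C\delta .$$
Moreover, the partial derivatives of order $j$ of $\log|G|^2-\log|F|^2$ at the origin are at most $C_j\delta$ in modulus, where $C_j$ depends only on $j$.
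\end{lemma}

\begin{proof}
Let $Q(z,w)$ be holomorphic in $z$ and antiholomorphic in $w$, and let $u_1,\dots,u_a$, $v_1,\dots,v_b$ be unit vectors. Apply Cauchy's inequality on the polydisc $z=\sum s_iu_i$, $w=\sum t_iv_i$, $|s_i|<1/a$, $|t_i|<1/b$. It gives
$$\big|\partial_{u_1}\cdots\partial_{u_a}\bar\partial_{v_1}\cdots\bar\partial_{v_b}Q(z,z)\big|_{z=0}\leq a^ab^b\sup|Q| .$$
So these derivatives of $|F|^2$ are at most $4a^ab^b$, and those of $|G|^2$ differ from them by at most $a^ab^b\delta$. A directional derivative of $\log|F|^2$ of positive order is a universal polynomial in such derivatives and in $|F|^{-2}$. This proves the last assertion, for derivatives along arbitrary unit vectors, and the estimate for $g_G-g_F$.

In particular $g_G(0)\geq\frac14g_0$. So the inverse metrics are bounded and differ by at most $C\delta$ in operator norm. For unit vectors $u,w$, the Euclidean norm of the covector $(\varphi_{uw\bar b})_b$ is the maximum of $|\varphi_{uw\bar v}|$ over unit vectors $v$. Hence these covectors are bounded by $C$ for both potentials, and differ by at most $C\delta$. The curvature estimate now follows from (\ref{curv}).
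\end{proof}

\subsection{The Bergman embedding}\label{bergman}

Let $(M,\omega)$ be a Hodge manifold, so that $\omega=-i\partial\bar\partial\log|\sigma_L|^2$ for local holomorphic frames $\sigma_L$ of $L$. The symbols $O(\cdot)$ and $o(1)$ refer to $k\to\infty$. They are uniform on $M$, but may depend on $M$ and on other fixed data.

The distance $d$ and the balls $B(x,s)$ of $M$ are those of the \emph{rescaled} metric $k\omega$. We use the measure $\mu=(k\omega)^n/((2\pi)^nn!)$.

By compactness, every $x\in M$ is the centre of holomorphic coordinates $\zeta$, on a ball of fixed radius, with a frame $\sigma_L$ such that $-\log|\sigma_L|^2=|\zeta|^2+O(|\zeta|^3)$. These can be chosen with bounds on all derivatives which are uniform in $x$. We call $z=\sqrt k\,\zeta$, together with the frame $\sigma=\sigma_L^k$, the \textit{standard chart} at $x$. For $|z|\leq k^{1/7}$,
\begin{equation}\label{chart}
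|\sigma(z)|^2=(1+o(1))e^{-|z|^2},\qquad k\omega=\omega_0+O(|z|/\sqrt k).
\end{equation}
In particular,
\begin{equation}\label{vol}
\mu(B(x,s))=(1+o(1))\,s^{2n}/n!\qquad\text{for }s\leq k^{1/8}.
\end{equation}

Let $P(x,y)$ be the Bergman kernel of $H^0(M,L^k)\subset L^2(\mu)$. We use two well-known facts about it.

\smallskip

\noindent(B1) $|P(x,x)|=1+O(1/k)$ in every $C^r$ norm of the fixed metric $\omega$ \cite{Cat,Ze}.

\smallskip

\noindent(B2) For every $a>0$ there is $\beta>0$ such that $|P(x,y)|=O(k^{-a})$ when $d(x,y)\geq\beta\sqrt{\log k}$, and $|P(x,y)|=(1+o(1))e^{-d(x,y)^2/2}$ otherwise \cite[\S2]{SZ}.

\smallskip

Thus, for any fixed $a$ and large $k$,
\begin{equation}\label{decay}
|P(x,y)|\leq\min\big\{2,\ 2e^{-d(x,y)^2/2}+k^{-a}\big\}\qquad\text{for all }x,y\in M.
\end{equation}

Let $\cH=L^2(M,\bar L^k)$ and $\Phi(x)=P(x,\cdot\,)$. Then $\Phi$ is a holomorphic section of $L^k\otimes\cH$, and $\langle\Phi(x),\Phi(y)\rangle=P(x,y)$. In estimates we regard $\Phi(x)$ as a vector of $\cH$, by choosing a unit vector in $L^k_x$. The projectivization of $\Phi$ is Tian's embedding. By (B1), it induces the form
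\begin{equation}\label{omegak}
\omega_k=k\omega+i\partial\bar\partial\log|P(x,x)|=k\big(\omega+O(k^{-2})\big)\qquad\text{in every }C^r.
\end{equation}
In a standard chart $\Phi=\sigma\otimes F$, where $F$ is holomorphic and
\begin{equation}\label{F}
|F(z)|=(1+o(1))e^{|z|^2/2}\qquad\text{for }|z|\leq k^{1/7}.
\end{equation}
So, for large $k$, the map $F$ satisfies the hypotheses of Lemma~\ref{cauchy} on the unit ball.

\subsection{Random linear maps}

Let $V$ be a finite dimensional Hermitian space. A \textit{Gaussian map} $\Gamma:V\to\C^m$ is a random linear map whose entries, in orthonormal bases, are independent centred complex Gaussians of variance $1/m$. Its restrictions to mutually orthogonal subspaces are independent Gaussian maps. The following form of the Johnson--Lindenstrauss lemma is standard. We derive it from the literature in the Appendix.

\begin{lemma}\label{JL}
Let $T\subset V$ be contained in the ball of radius $2$, and in the image of an $A$-Lipschitz map defined on the unit ball of $\RR^D$, where $A\geq2$. Let $0<\delta\leq1$ and $m\geq C\delta^{-2}D\log A$. Then, with probability at least $1-4e^{-c\delta^2m}$,
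$$|\langle\Gamma x,\Gamma y\rangle-\langle x,y\rangle|\leq\delta\qquad\text{for all }x,y\in T.$$
\end{lemma}

We also need the \textit{Lov\'asz Local Lemma} \cite[Corollary 5.1.2]{AS}. Consider finitely many events of probability at most $p$. Suppose that each of them is independent of the family of all the others, after at most $\Delta$ of those are left out. If $ep(\Delta+1)\leq1$, then with positive probability none of the events occurs.

\section{Projecting the Bergman embedding}\label{S2}

In this section we construct the projections. In \S~\ref{cells} we show that $\Phi(x)$ almost lies in a space of small dimension attached to the cells near $x$. In \S~\ref{sharing} we map all these spaces into one $\C^m$.

\subsection{Cells and local polynomials}\label{cells}

Fix $b>0$ and let $\rho$ satisfy
\begin{equation}\label{rho}
C_0\,n\leq\rho^2\leq b\log k,
\end{equation}
where $C_0$ is a large absolute constant. Since $\log t=o(t)$ as $t\to\infty$, for any given absolute constant $A$ we may take $C_0$ so large that
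\begin{equation}\label{moderate}
(A\rho^2/n)^n\leq e^{\rho^2/20}.
\end{equation}

Let $\{x_j\}$ be a maximal $\rho$-separated subset of $M$. Partition $M$ into measurable cells $Q_j$ by assigning each point to a nearest $x_j$. Then $Q_j$ lies within distance $\rho$ of $x_j$. We write $j\sim i$ if $d(x_i,x_j)\leq6\rho$.

Let $J=\lceil15\rho^2\rceil$. Let $\cE_j\subset\cH$ be the space of sections which vanish outside $Q_j$ and, on $Q_j$, have the form $\overline{q(z)\sigma}$. Here $(z,\sigma)$ is the standard chart at $x_j$, and $q$ is a holomorphic polynomial of degree at most $J$. The spaces $\cE_j$ are mutually orthogonal. Let $\pi_j$ be the orthogonal projection onto $\cE_j$, and put
$$\cE=\bigoplus_j\cE_j,\qquad \pi^i=\sum_{j\sim i}\pi_j .$$

\begin{proposition}\label{local}
For large $k$ and every $\rho$ as in (\ref{rho}), the following hold.
\begin{enumerate}
\item[(i)] For each $i$, at most $2\cdot25^{2n}$ indices $j$ satisfy $d(x_i,x_j)\leq12\rho$.
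\item[(ii)] $\dim\cE_j\leq(50\rho^2/n)^n$.
\item[(iii)] If $d(x,x_i)\leq2\rho$, then
$$\sum_{j\not\sim i}|\pi_j\Phi(x)|\leq e^{-\rho^2}\qquad\text{and}\qquad|\Phi(x)-\pi^i\Phi(x)|\leq e^{-\rho^2}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
The open balls $B(x_j,\rho/2)$ are disjoint. By (\ref{vol}) there are $O(k^n)$ cells in all, and
\begin{equation}\label{count}
\#\{j:d(x_i,x_j)\leq l\rho\}\leq2(2l+1)^{2n}\qquad\text{if }(l+1)\rho\leq k^{1/8}.
\end{equation}
This gives (i). Part (ii) follows from $\binom{n+J}{n}\leq(e(n+J)/n)^n$ and $n+J\leq17\rho^2$.

Let $v=\max_j\mu(Q_j)$. By (\ref{vol}) and (\ref{moderate}), $v\leq2(e\rho^2/n)^n\leq e^{\rho^2/20}$. Write $|\cdot|_{Q_j}$ for the $L^2$ norm over $Q_j$.

Suppose that $j\not\sim i$. Then $l\rho<d(x_i,x_j)\leq(l+1)\rho$ for some integer $l\geq6$, and $d(x,Q_j)\geq(l-3)\rho$. We use (\ref{decay}) with $a=n+3b+1$. If $(l+2)\rho>k^{1/8}$, the Gaussian term in (\ref{decay}) is at most $k^{-a}$. For the other values of $l$ we count the cells by (\ref{count}). Hence
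$$\sum_{j\not\sim i}|\Phi(x)|_{Q_j}\leq4v^{1/2}\sum_{l\geq6}(2l+3)^{2n}e^{-(l-3)^2\rho^2/2}+O(v^{1/2}k^{n-a}).$$
For large $C_0$ we have $(2l+3)^{2n}\leq e^{(l-3)^2\rho^2/10}$ for all $l\geq6$, so the series is at most $e^{-3\rho^2}$. Also $k^{n-a}\leq e^{-3\rho^2}/k$. Therefore
\begin{equation}\label{far}
\sum_{j\not\sim i}|\Phi(x)|_{Q_j}\leq e^{-2\rho^2}.
\end{equation}
Since $|\pi_j\Phi(x)|\leq|\Phi(x)|_{Q_j}$, this proves the first inequality in (iii).

Now let $j\sim i$. In the standard chart at $x_j$ we have $\Phi(x)=\overline{u(z)\sigma}$, with $u$ holomorphic. By (\ref{chart}) and (\ref{decay}), $|u|\leq4e^{8\rho^2}$ on $|z|\leq4\rho$. The cell $Q_j$ lies in $|z|\leq2\rho$. There, by Cauchy's inequality along complex lines through the origin, $u$ differs from its Taylor polynomial of degree $J$ by at most
$$2^{-J}\cdot4e^{8\rho^2}\leq4e^{-2\rho^2}.$$
Since $|\sigma|\leq2$, we get $|\Phi(x)-\pi_j\Phi(x)|_{Q_j}\leq8v^{1/2}e^{-2\rho^2}$. Summing over $j\sim i$ and adding (\ref{far}) gives
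$$|\Phi(x)-\pi^i\Phi(x)|\leq(16\cdot25^{2n}v^{1/2}+1)\,e^{-2\rho^2}\leq e^{-\rho^2}.\qedhere$$
\end{proof}

\subsection{Sharing coordinates between distant cells}\label{sharing}

We can now prove the result on which Theorems~\ref{tian} and \ref{nash} rest.

\begin{theorem}\label{tool}
Let $(M,\omega)$ be a Hodge manifold of dimension $n$, let $b>0$ and let $k$ be large. Let $k^{-b}\leq\delta\leq1/2$, put $\lambda=\log(1/\delta)$, and suppose that
$$m\geq\big(C(1+\lambda/n)\big)^n\qquad\text{or}\qquad m\geq C\delta^{-2}n\log(2n+\lambda).$$
Then there is a bounded linear map $\Gamma:\cH\to\C^m$ such that
\begin{equation}\label{goal}
|\langle\Gamma\Phi(x),\Gamma\Phi(y)\rangle-P(x,y)|\leq\delta\qquad\text{whenever }d(x,y)\leq3 .
\end{equation}
\end{theorem}

\begin{proof}
Take $\rho^2=C_1(n+\lambda)$, where $C_1\geq C_0$ is a large absolute constant. For large $k$, condition (\ref{rho}) holds with $C_1(b+1)$ in place of $b$. We look for a map $\Gamma$ which vanishes on $\cE^\perp$ and satisfies, for every $i$,
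\begin{enumerate}
\item[(a$_i$)] $\|\Gamma|_{\cE_i}\|\leq e^{\rho^2/2}$;
\item[(b$_i$)] for all $x,y$ within distance $2\rho$ of $x_i$,
$$|\langle\Gamma\pi^i\Phi(x),\Gamma\pi^i\Phi(y)\rangle-\langle\pi^i\Phi(x),\pi^i\Phi(y)\rangle|\leq\delta/2 .$$
\end{enumerate}

These conditions imply (\ref{goal}). Indeed, let $d(x,y)\leq3$ and $x\in Q_i$. Both points lie within $2\rho$ of $x_i$. By the conditions (a$_j$) and Proposition~\ref{local}(iii),
$$|\Gamma\Phi(x)-\Gamma\pi^i\Phi(x)|\leq\sum_{j\not\sim i}|\Gamma\pi_j\Phi(x)|\leq e^{-\rho^2/2},$$
while $|\Phi(x)-\pi^i\Phi(x)|\leq e^{-\rho^2}$. The vectors $\pi^i\Phi(x)$ and $\Gamma\pi^i\Phi(x)$ have norm at most $2$, by (B1) and (b$_i$). The same holds for $y$. So the left hand side of (\ref{goal}) is at most $\delta/2+10e^{-\rho^2/2}$. This is at most $\delta$ if $C_1$ is large.

\smallskip

\textit{First construction.} By Proposition~\ref{local}(i), we can colour the indices greedily with at most $2\cdot25^{2n}$ colours, so that distinct centres within distance $12\rho$ have different colours. Take one copy of $\C^q$ for each colour, where $q=\max\dim\cE_j$, and form their orthogonal sum. Let $\Gamma$ map each $\cE_j$ isometrically into the copy which has the colour of $j$.

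Then (a$_i$) is clear. The indices $j\sim i$ have pairwise different colours. So $\Gamma$ is an isometry on the image of $\pi^i$, and (b$_i$) holds. By Proposition~\ref{local}(ii), the dimension of the target is at most
$$2\cdot25^{2n}(50\rho^2/n)^n\leq\big(C(1+\lambda/n)\big)^n .$$

\smallskip

\textit{Second construction.} Let $m\geq C\delta^{-2}n\log(2n+\lambda)$, and let $\Gamma:\cE\to\C^m$ be a Gaussian map. Let $\mathcal B_i$ be the event that (a$_i$) or (b$_i$) fails.

Put $q_i=\dim\cE_i$. The squared Hilbert--Schmidt norm of $\sqrt m\,\Gamma|_{\cE_i}$ is a sum $X$ of $mq_i$ independent exponential variables of mean $1$. Thus $\mathbb E\,e^{X/2}=2^{mq_i}$, and the probability that $X>2mq_i$ is at most $(2/e)^{m}$. Since $2q_i\leq e^{\rho^2}$, this bounds the probability that (a$_i$) fails.

For (b$_i$), write $\Phi=\sigma\otimes F$ in the standard chart at $x_i$ and consider
$$T_i=\{e^{-|z|^2/2}\,\pi^iF(z):|z|\leq3\rho\}.$$
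By (\ref{F}), this set lies in the ball of radius $2$. Again by (\ref{F}), if $|z|\leq3\rho$ then $|F|\leq Ce^{|z|^2/2}$ on the ball of radius $1/\rho$ around $z$. Cauchy's inequality gives $\|dF(z)\|\leq C\rho\,e^{|z|^2/2}$. So $z\mapsto e^{-|z|^2/2}\pi^iF(z)$ is $C\rho$-Lipschitz on $|z|\leq3\rho$. Lemma~\ref{JL} therefore applies to $T_i$ with $D=2n$, $A=C\rho^2$ and error $\delta/4$. By (\ref{chart}), the vectors $\pi^i\Phi(x)$ in (b$_i$) are elements of $T_i$ multiplied by scalars of modulus $1+o(1)$. Altogether,
$$\mathbb P(\mathcal B_i)\leq5e^{-c\delta^2m}.$$

The event $\mathcal B_i$ depends only on the maps $\Gamma|_{\cE_j}$ with $j\sim i$. Hence it is independent of the family of all $\mathcal B_{i'}$ with $d(x_i,x_{i'})>12\rho$. Our assumption on $m$ gives
$$e\cdot5e^{-c\delta^2m}\cdot2\cdot25^{2n}\leq1 .$$
By Proposition~\ref{local}(i) and the Local Lemma, some $\Gamma$ avoids all the events $\mathcal B_i$.
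\end{proof}

\begin{corollary}\label{metric}
Let $\Gamma$ be as in Theorem~\ref{tool}, with $\delta\leq c$. Then the $m$ holomorphic sections $\Gamma\Phi$ of $L^k$ define an immersion $f:M\to\C P^{m-1}$. The metric $f^*\FS$ and its curvature tensor differ from those of $\omega_k$ by at most $C\delta$, in the norm given by $k\omega$. Moreover, for every $r$,
$$\big\|\tfrac1k(f^*\FS-\omega_k)\big\|_{C^r}=O(k^{r/2}\delta),$$
where the $C^r$ norm is that of the fixed metric $\omega$.
\end{corollary}

\begin{proof}
The unit ball of a standard chart has diameter at most $3$, and $|\sigma|^{-2}\leq3$ on it. By (\ref{goal}), Lemma~\ref{cauchy} applies to $F$ and $G=\Gamma F$, with error $3\delta$. This proves the first two assertions.

We have $f^*\FS-\omega_k=i\partial\bar\partial\psi$, where $\psi=\log|G|^2-\log|F|^2$. In the coordinates $\zeta=z/\sqrt k$, the derivatives of order $j+2$ of $\psi$ at the centre are $O(k^{1+j/2}\delta)$. The centre is arbitrary and the charts are uniform, so the last assertion follows.
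\end{proof}

\section{Hodge metrics in small codimension}\label{S3}

The upper bounds in Theorems~\ref{tian} and \ref{nash} follow directly from Section~\ref{S2}. For the lower bounds we need a quantitative version of Calabi's theorem that $\C^n$ is not projectively induced.

\begin{proposition}\label{lower}
Let $0<\eps\leq1/2$ and $\ell=\log(1/\eps)$. Let $f$ be a holomorphic map from the ball $|z|<\sqrt\ell$ of $\C^n$ into $\C P^N$, such that
$$(1-\eps)\omega_0\leq f^*\FS\leq(1+\eps)\omega_0 .$$
Then $N\geq c\,n(1+c\,\ell/n)^n$.
\end{proposition}

\begin{proof}
Since $N\geq n$ and $(1+c\,\ell/n)^n\leq e^{c\ell}$, we may assume that $\ell$ exceeds a large absolute constant. Put $\rho=\sqrt\ell/2$, and let $\hat z\in\C^{N+1}$ denote a unit vector over $f(z)$.

\smallskip

\textit{Step 1.} We claim that
\begin{equation}\label{overlap}
|\langle\hat z,\hat w\rangle|\leq3e^{-|z-w|^2/2}\qquad\text{if }|w|<\rho\text{ and }|z-w|\leq\rho/4 .
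\end{equation}
Take a unitary affine coordinate $\zeta$ on a complex line through $w$ and $z$, in which $w=0$ and $z=t\geq0$. Let $F$ be a nowhere vanishing holomorphic lift of $f$ over the disc $|\zeta|\leq\rho$. The function $\psi=\log|F|^2-|\zeta|^2$ satisfies $|\psi_{\zeta\bar\zeta}|\leq\eps$. After multiplying $F$ by the exponential of a holomorphic function, we may assume that $\psi$ vanishes on the boundary. The maximum principle then gives
\begin{equation}\label{lift}
|F|^2=e^{|\zeta|^2+\psi},\qquad|\psi|\leq\eps\rho^2\leq1/10 .
\end{equation}

The function $Q(\zeta,\zeta')=\langle F(\zeta),F(\bar\zeta')\rangle-e^{\zeta\zeta'}$ is holomorphic on the bidisc. By (\ref{lift}),
$$|Q|\leq3e^{\rho^2},\qquad|Q(\zeta,\bar\zeta)|\leq2\eps\rho^2e^{\rho^2}.$$
Consider $s\mapsto Q(t/2+is,\,t/2-is)$ on the lower half of the disc $|s|\leq\rho/2$. The second bound applies on the diameter. The harmonic measure of the diameter at $s=-it/2$ is $1-\frac4\pi\arctan(t/\rho)\geq\frac12$. By the two constants theorem,
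$$|Q(t,0)|^2\leq6\eps\rho^2e^{2\rho^2}=\tfrac32\,\ell\,e^{-\ell/2}\leq1 .$$
So $|\langle F(t),F(0)\rangle|\leq2$, and (\ref{overlap}) follows from (\ref{lift}).

\smallskip

\textit{Step 2.} Let $\widehat T_z\subset\C^{N+1}$ be the $(n+1)$-dimensional subspace over the projective tangent space of $f$ at $z$, and let $\Pi_z$ be the orthogonal projection onto it. Let $|z|<\rho$.

A unit vector $\xi\in\widehat T_z$ lies in the span of $F(0)$ and $F'(0)$, where $F$ is a lift as in (\ref{lift}) along a suitable complex line through $z$. These two vectors have norm at most $C$, and
$$|F(0)\wedge F'(0)|^2\geq(1-\eps)|F(0)|^4\geq c .$$
So the two coefficients of $\xi$ are bounded by $C$. By Cauchy's formula on $|\zeta|=1$, the vector $\xi$ is an integral of vectors $\hat z'$ with $|z'-z|=1$, against a complex measure of total mass at most $C$.

Let $\Omega=[0,a]^{2n}\subset\C^n$ be the cube of diameter $\rho/8$, so that $a^2=\ell/(512n)$. Let $z,w\in\Omega$ and $|z'-z|=|w'-w|=1$. Then (\ref{overlap}) applies to $z',w'$, and $|z'-w'|^2\geq\frac12|z-w|^2-4$. Hence $\|\Pi_z\Pi_w\|\leq Ce^{-|z-w|^2/4}$, and
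$$\tr(\Pi_z\Pi_w)\leq(n+1)\|\Pi_z\Pi_w\|^2\leq C(n+1)e^{-|z-w|^2/2}.$$

\smallskip

\textit{Step 3.} Let $S$ be the average of $\Pi_z$ over $\Omega$. It is a Hermitian operator on $\C^{N+1}$ with trace $n+1$. By the Cauchy--Schwarz inequality and Step 2,
$$(n+1)^2\leq(N+1)\tr S^2\leq C(N+1)(n+1)\,\phi(a)^{2n},$$
where $\phi(a)=\int_0^1\!\int_0^1e^{-a^2(s-t)^2/2}\,ds\,dt$. The function $\phi$ is continuous and less than $1$ for $a>0$. It equals $1-a^2/12+O(a^4)$ near $0$, and it is at most $\sqrt{2\pi}/a$. Hence $\phi(a)^2\leq(1+ca^2)^{-1}$ for all $a$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tian}]
For (1), apply Theorem~\ref{tool} with $\delta=k^{-2-r/2}$ and the first bound on $m$. For large $k$ we can take $m$ between $2n+2$ and $(C(r+1)\log k/n)^n$. By Corollary~\ref{metric} and (\ref{omegak}), the resulting immersion satisfies $\|\frac1kf^*\FS-\omega\|_{C^r}=O(k^{-2})$. We perturb it to an embedding as in \S~\ref{notation}.

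For (2) we may assume that $\gamma<1/2$. Put $\eps=k^{-\gamma/2}$, so that $\ell=\frac\gamma2\log k$. By (\ref{chart}), for large $k$ the map $f_k$ satisfies the hypothesis of Proposition~\ref{lower} in any standard chart. Thus $N_k\geq c\,n\,(c\gamma\log k/n)^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nash}]
Apply Theorem~\ref{tool} with $\delta=c\eps$ and $k$ large. By (\ref{omegak}), the curvature tensor of $\omega_k$ is $O(1/k)$ in the norm given by $k\omega$. So Corollary~\ref{metric} and (\ref{sect}), followed by a small perturbation, give an $\eps$-homothety into $\C P^N$ with $|K|\leq\eps$, provided that
$$N\geq\big(C(1+\ell/n)\big)^n\qquad\text{or}\qquad N\geq C\eps^{-2}n\log(2n+\ell).$$
The manifold affects only how large $k$ must be.

If $\ell\geq n$, the first threshold is at most $(2C\ell/n)^n$. If $\ell\leq n$, we use $e^{2t}\leq1+7t$ on $[0,1]$ to get $\eps^{-2}\leq(1+7\ell/n)^n$. The second threshold is then at most $Cn\log(2n)(1+7\ell/n)^n$. This proves the upper bounds.

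For the lower bound, let $M$ be an abelian variety with a flat Hodge metric. For every $t>0$, the universal cover of $(M,t\omega)$ is $(\C^n,\omega_0)$. So Proposition~\ref{lower} applies to every $\eps$-homothety of $M$.
\end{proof}

\begin{corollary}\label{rate}
Let $(M,\omega)$ be a Hodge manifold of dimension $n$ and let $r\geq0$. For every large $N$ there are a holomorphic embedding $f:M\to\C P^N$ and $t>0$ such that
$$\big\|\tfrac1tf^*\FS-\omega\big\|_{C^r}\leq\exp\big(-c\,nN^{1/n}/(r+1)\big).$$
For a flat abelian variety, the $C^0$ error is at least $\exp(-CnN^{1/n})$ for all $f$ and $t$.
\end{corollary}

\begin{proof}
For the first part, use Theorem~\ref{tian}(1) with the largest $k$ for which its bound on $N_k$ does not exceed $N$. For the second, solve the inequality of Proposition~\ref{lower} for $\ell$.
\end{proof}

\section{Positively curved complex submanifolds}\label{S4}

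We now turn to the submanifolds with non-transitive normal holonomy. They are parametrized by quadratic maps, so a single random projection is enough and no localization is needed.

\begin{proposition}\label{parallel}
Let $M^n$ be a full complete complex submanifold of a complex projective space with non-transitive normal holonomy. Let $0<\eps\leq1$ and $N\geq Cn/\eps^2$. Then some linear map to $\C^{N+1}$ induces an embedding of $M$ in $\C P^N$ whose metric and curvature tensor differ from the original ones by at most $\eps$.
\end{proposition}

\begin{proof}
By \cite{CDO} and the classification of Hermitian symmetric spaces, $M$ is the complex Cayley plane in $\C P^{26}$, for which there is nothing to prove, or the projectivization of one of the cones
$$\{u\otimes u\},\qquad\{u\otimes v\},\qquad\{u\wedge v\}.$$
Let $T$ be the part of the cone given by $|u|,|v|\leq\sqrt2$. It satisfies the hypotheses of Lemma~\ref{JL} with $D\leq10n$ and $A\leq C$. So there is a linear map $\Gamma$ into $\C^{N+1}$ which changes the inner products in $T$ by at most $c\eps$.

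Around any point of $M$ we have, in the three cases, the lift
$$F(z)=(u+z/\sqrt2)^{\otimes2},\quad F(z)=(u+z_1)\otimes(v+z_2),\quad F(z)=(u+z_1)\wedge(v+z_2).$$
Here $u,v$ are unit vectors. In the first case $z\perp u$. In the second, $z_1\perp u$ and $z_2\perp v$. In the third, $u\perp v$ and $z_1,z_2$ are orthogonal to both. In each case $F$ maps the unit ball into $T$, with $|F(0)|=1$ and $g_F(0)=g_0$. Apply Lemma~\ref{cauchy} to $F$ and $\Gamma F$. A small generic perturbation of $\Gamma$ then gives an embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ogiue}]
\textit{Upper bounds.} The Veronese submanifold has codimension $n(n+1)/2\leq n^2$ and curvature tensor $\frac12R^0$. Thus $H=2$ and $K\geq1/2$. Apply Proposition~\ref{parallel} to it, with $c\eps$ in place of $\eps$. By (\ref{sect}) we obtain a compact submanifold of codimension at most $Cn/\eps^2$ with
$$|H-2|\leq\eps,\qquad K\geq\tfrac12-\eps .$$
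It is not totally geodesic, and its holomorphic curvature is $(1-\eps)$-pinched. Together with the Veronese submanifold itself, this gives the upper bound in (1). Taking $\eps=1/4$ gives the one in (2).

\smallskip

\textit{Lower bound in (1).} Let $M$ have codimension $p$, and let $(1-\eps)h\leq H\leq h$. By Ros's theorem \cite{Ro}, a complete complex submanifold with $H>2$ is totally geodesic. Hence $(1-\eps)h\leq2$, and $h\leq8/3$. Put $a=2-h/2$, so that $2/3\leq a\leq2$. The Gauss equation gives
$$a\leq|\alpha(v,v)|^2\leq a+2\eps\qquad\text{for all unit vectors }v .$$
Fix a point and consider the tensor
$$S(u,\bar v,w,\bar x)=\langle\alpha(u,w),\alpha(v,x)\rangle-\tfrac a2R^0(u,\bar v,w,\bar x).$$
It is symmetric in $u,w$ and in $v,x$, and $|S(v,\bar v,v,\bar v)|\leq2\eps|v|^4$. By polarization, $\|S\|\leq C\eps$. In a unitary basis $e_1,\dots,e_n$, fixing three arguments of $S$ leaves a covector of norm at most $\|S\|$. So the squares of the moduli of the components of $S$ add up to at most $Cn^3\eps^2$.

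Let $G$ be the Gram matrix of the $n^2$ normal vectors $\alpha(e_i,e_j)$. Its rank is at most $p$. Its trace is $n(n+1)/2$ times the mean of $|\alpha(v,v)|^2$ over the unit sphere, so $\tr G\geq n^2/3$. The matrix of $\frac12R^0$ is the projection onto the symmetric tensors, which has Hilbert--Schmidt norm at most $n$. Hence $\tr G^2\leq C(n^2+n^3\eps^2)$, and
$$p\geq\frac{(\tr G)^2}{\tr G^2}\geq\frac{c\,n^2}{1+n\eps^2}\geq c\min\{n^2,\,n/\eps^2\}.$$

\smallskip

\textit{Lower bound in (2).} We recall the argument. By the solution of Frankel's conjecture \cite{SY}, a compact K\"ahler manifold with $K>0$ is biholomorphic to $\C P^n$. So the immersion into $\C P^{n+p}$ is given by forms of some degree $q$, and $q\geq2$ because it is not totally geodesic. The Jacobian matrix of these forms is a fibrewise injective bundle map $\cO(1-q)^{n+1}\to\cO^{n+p+1}$. Its cokernel has rank $p$ and $n$-th Chern number $\binom{2n}{n}(q-1)^n\neq0$. Therefore $p\geq n$.
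\end{proof}

\section{Further comments}\label{S5}

Some assumption on the K\"ahler class is needed in Theorems~\ref{tian} and \ref{nash}. A uniform limit of forms $\frac1tf^*\FS$ has its class in the real span of the Chern classes of holomorphic line bundles. Conversely, a K\"ahler form whose class lies in this span is a smooth limit of multiples of Hodge forms. So Theorem~\ref{nash} extends to all such metrics.

\medskip

The characterization of \cite{CDO} cannot be detected by curvature inequalities with a margin independent of the dimension. Fix $\eps$ and let $n\geq C\eps^{-2}$. The projected Veronese submanifold of Proposition~\ref{parallel} can then be taken to span a smaller space than the Veronese submanifold does. So it is not in the list of \cite{CDO}, and in its span its normal holonomy is the full unitary group. Yet its metric and curvature are within $\eps$ of the symmetric ones.

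\medskip

If one only wants a counterexample to Ogiue's conjecture, no randomness is needed. Project the Veronese submanifold orthogonally along the unit vector $(n+1)^{-1/2}\sum e_a\otimes e_a$. This changes the inner products in the set $T$ of Proposition~\ref{parallel} by at most $4/(n+1)$. For large $n$, Lemma~\ref{cauchy} gives an immersion with $K>0$ in codimension $n(n+1)/2-1$. Theorem~\ref{ogiue} shows that the true threshold is linear in $n$.

\medskip

Several questions are not settled here. We have not computed the absolute constants, so we do not know the first dimension in which Ogiue's conjecture fails. For fixed $\eps$ we only know that $N(n,\eps)$ lies between constant multiples of $n$ and $n\log(2n)$. Finally, our results concern approximation. By Corollary~\ref{rate}, every K\"ahler--Einstein Hodge metric is induced from $\C P^N$, up to scale, with an error exponentially small in $N^{1/n}$. This does not decide whether those which are induced exactly must be homogeneous.

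\section*{Appendix}

We deduce Lemma~\ref{JL} from two standard results. For a bounded set $S\subset\RR^d$, let $w(S)=\mathbb E\sup_{x\in S}\langle\xi,x\rangle$, where $\xi$ is a standard Gaussian vector.

The first result is Dudley's inequality \cite[\S8.1]{Ve},
$$w(S)\leq C\int_0^{\operatorname{diam}S}\sqrt{\log\mathcal N(S,t)}\,dt,$$
where $\mathcal N(S,t)$ is the covering number of $S$ by balls of radius $t$.

The second is the matrix deviation inequality (\cite{LMPV}, see also \cite[\S9.1]{Ve}), which in the Gaussian case goes back to Gordon \cite{Go}. Let $Y$ be an $m\times d$ matrix with independent standard real Gaussian entries, let $S=-S$, and let $u\geq0$. Then, with probability at least $1-2e^{-u^2}$,
$$\sup_{x\in S}\big||Yx|-\sqrt m\,|x|\big|\leq C\Big(w(S)+u\sup_{x\in S}|x|\Big).$$

\begin{proof}[Proof of Lemma~\ref{JL}]
Let $T'=\bigcup_{a=0}^3i^aT$ and $S=T'+T'$. Then $\mathcal N(T',t)\leq4(1+4A/t)^D$. By Dudley's inequality,
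$$w(S)\leq2w(T')\leq C\sqrt{D\log A}.$$
The set $S$ is symmetric and lies in the ball of radius $4$.

Regard $V$ as a real Euclidean space. Each of $\sqrt{2m}\operatorname{Re}\Gamma$ and $\sqrt{2m}\operatorname{Im}\Gamma$ is a standard real Gaussian matrix. Apply the deviation inequality to both, with $u=c\delta\sqrt m$. With probability at least $1-4e^{-c\delta^2m}$, both $\sqrt2\,|\operatorname{Re}\Gamma x|$ and $\sqrt2\,|\operatorname{Im}\Gamma x|$ are within $\delta/10$ of $|x|$ for all $x\in S$. Then $\big||\Gamma x|^2-|x|^2\big|\leq\delta$ on $S$. The identity
$$\langle x,y\rangle=\tfrac14\sum_{a=0}^3i^a|x+i^ay|^2$$
completes the proof.
\end{proof}

\end{document}
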